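\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Restriction estimates on two-step groups]{Restriction estimates for the spectral projections of sub-Laplacians on two-step groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all two-step stratified groups on which the spectral projections of the sub-Laplacian satisfy an $L^p$--$L^{p'}$ restriction estimate for some $p>1$. The criterion is Diophantine, and every M\'etivier group whose center has dimension at least two satisfies it. The full Stein--Tomas range, however, fails on some M\'etivier groups. We give a convexity condition which is necessary for that range, and which is sufficient when the center is two-dimensional or the eigenvalues of the structure matrices have constant multiplicities.
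\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a two-step stratified Lie group, written as $\R^{d_1}\times\R^{d_2}$ with the product
\[
(x,u)(y,v)=(x+y,\,u+v+\tfrac12[x,y]),\qquad \mu\cdot[x,y]=\langle J_\mu x,y\rangle .
\]
Here $\mu\mapsto J_\mu$ is an injective linear map from $\R^{d_2}$ to the real skew-symmetric $d_1\times d_1$ matrices. The group is a \emph{M\'etivier group} if $J_\mu$ is invertible for all $\mu\ne0$, and is of \emph{Heisenberg type} if $J_\mu^2=-|\mu|^2I$. The sub-Laplacian is
\[
L=-\sum_{j=1}^{d_1}\big(\partial_{x_j}+\tfrac12[x,e_j]\cdot\nabla_u\big)^2 .
\]
The Fourier transform in $u$ turns $L$ into the family of twisted Laplacians $L^\mu=-\sum_j(\partial_{x_j}+\frac i2(J_\mu x)_j)^2$.

The spectral resolution of $L$ has the form $F(L)=\int_0^\infty F(\lambda)\cP_\lambda\,d\lambda$, where $\cP_\lambda$ is convolution with a bounded function. The analogue on $G$ of the Stein--Tomas theorem is the estimate
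\begin{equation}\label{R}
\|\cP_\lambda f\|_{p'}\le C\lambda^{Q(\frac1p-\frac12)-1}\|f\|_p,\qquad Q=d_1+2d_2,
\end{equation}
where $1\le p\le2$. By dilation it is equivalent to its case $\lambda=1$, and it always holds for $p=1$.

M\"uller \cite{Mu} showed that on the Heisenberg group \eqref{R} holds for no other $p$; see \cite{MNSS} for the way this affects the Bochner--Riesz problem. On groups of Heisenberg type, \eqref{R} holds in the Stein--Tomas range of the center,
\begin{equation}\label{ST}
1\le p\le \frac{2(d_2+1)}{d_2+3}
\end{equation}
(see Liu and Wang \cite{LW} and the references in \cite{Ni}). Casarino and Ciatti \cite{CC} stated the same result, in a mixed norm form, for all M\'etivier groups, but the proof was later found to be erroneous. They also obtained mixed norm estimates on the free group with three generators \cite{CC2}. Niedorf \cite{Ni} proved substitutes for \eqref{R} on all two-step groups, in which the $L^2$ norm of the multiplier is replaced by a larger norm of Cowling--Sikora type. As he explains, these do not yield \eqref{R}, and he records as open the question whether the restriction theorem extends beyond Heisenberg type, in particular to M\'etivier groups.

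A related question is the validity of the dispersive estimate
\begin{equation}\label{D}
\|e^{-itL}\chi(L)\|_{1\to\infty}\le C_\chi|t|^{-\sigma}\qquad\text{for all }\chi\in C_c^\infty(0,\infty).
\end{equation}
There is no decay on the Heisenberg group \cite{BGX}, while $\sigma=(d_2-1)/2$ on groups of Heisenberg type \cite{DH}. Bahouri, Fermanian-Kammerer and Gallagher \cite{BFG} obtained sharp decay on two-step groups for suitably localized data, assuming that the eigenvalues of $L^\mu$ have Hessians of maximal rank in $\mu$.

In this paper we decide exactly when \eqref{R} and \eqref{D} hold with nontrivial exponents, and we answer the question about M\'etivier groups.

We need some notation. Let $2n$ be the maximal rank of $J_\mu$, and let $r=d_1-2n$. Let $\Omega$ be the set of $\mu$ for which the number of distinct eigenvalues of $J_\mu$ is maximal. It is a dense open cone with finitely many components, which we call \emph{chambers}. On $\Omega$ the Hermitian matrix $iJ_\mu$ has $n$ positive eigenvalues $b_1(\mu)\ge\dots\ge b_n(\mu)$, and these are real analytic. We set
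\[
\Lambda_c=\sum_{j=1}^nc_jb_j\quad(c\in\R^n),\qquad \lambda_k=\Lambda_{2k+\one}\quad(k\in\N_0^n),
\]
where $\one=(1,\dots,1)$. When $r=0$, the numbers $\lambda_k(\mu)$ are the eigenvalues of $L^\mu$.

\begin{defn}
Let $r=0$. For a chamber $D$, let $V_D$ be the space of $c\in\R^n$ for which $\Lambda_c$ agrees on $D$ with a linear function. We call $G$ \emph{nonresonant} if there are $c_0,\kappa>0$ such that
\[
\dist(2k+\one,V_D)\ge c_0(1+|k|)^{-\kappa}\quad\text{for all }k\in\N_0^n\text{ and all chambers }D .
\]
\end{defn}

\begin{thm}\label{main}
For a two-step stratified group $G$ the following are equivalent.
\begin{enumerate}
\item[$(a)$] The estimate \eqref{R} holds for some $p>1$.
\item[$(b)$] The estimate \eqref{D} holds for some $\sigma>0$.
\item[$(c)$] Either $r\ge1$, or $r=0$ and $G$ is nonresonant.
\end{enumerate}
Every M\'etivier group with $d_2\ge2$ has these properties.
\end{thm}

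If $d_2=1$ and $r=0$, then $V_D=\R^n$, and we recover the negative results of \cite{Mu,BGX}.

We turn to the range \eqref{ST}. On a M\'etivier group the function $\lambda_0=b_1+\dots+b_n=\frac12\tr(-J_\mu^2)^{1/2}$ is analytic away from the origin.

\begin{defn}
A M\'etivier group is \emph{convex} if every $b_j$ has positive semidefinite Hessian on $\Omega$ and the Hessian of $\lambda_0$ has rank $d_2-1$ at every $\mu\neq0$. It is \emph{regular} if $iJ_\mu$ has a smooth orthonormal basis of eigenvectors near every $\mu\ne0$.
\end{defn}

A M\'etivier group is regular if the multiplicities of the eigenvalues are constant on $\R^{d_2}\setminus\{0\}$. By Rellich's theorem it is also regular whenever $d_2=2$.

\begin{thm}\label{convex}
Let $G$ be a M\'etivier group with $d_2\ge2$.
\begin{enumerate}
\item[$(i)$] If $G$ is not convex, then \eqref{R} fails for $p>\frac{2(3d_2+2)}{3d_2+8}$, hence in part of the range \eqref{ST}.
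\item[$(ii)$] If $G$ is convex and regular, then \eqref{R} holds if and only if $p$ satisfies \eqref{ST}, and \eqref{D} holds with $\sigma=(d_2-1)/2$.
\end{enumerate}
\end{thm}

For $d_2=2$ we can say more. Let $h_1,\dots,h_n$ be real analytic functions on $\R$ which list the positive eigenvalues of $iJ_{(\cos\vartheta,\sin\vartheta)}$. For $c\in[0,\infty)^n\setminus\{0\}$, let $m(c)-2$ be the highest order of a zero of $\sum_jc_j(h_j+h_j'')$, with $m(c)=2$ if there is no zero. Put $m^*=\sup_cm(c)$ and $m_*=\sup_km(2k+\one)$.

\begin{thm}\label{two}
Let $G$ be a M\'etivier group with $d_2=2$. Then $m^*<\infty$. The estimate \eqref{R} holds for $p\le\frac{2m^*+2}{2m^*+1}$ and fails for $p>\frac{2m_*+2}{2m_*+1}$.
\end{thm}

The following examples show that all these cases occur.

\begin{prop}\label{ex}
\begin{enumerate}
\item[$(i)$] There are M\'etivier groups with $(d_1,d_2)=(4,2)$, not of Heisenberg type, on which \eqref{R} holds exactly for $p\le6/5$. There are others on which it holds exactly for $p\le10/9$.
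\item[$(ii)$] For every $d_2\ge2$ and $p>1$ there is a M\'etivier group with center of dimension $d_2$ on which \eqref{R} fails. Its structure matrices can be taken arbitrarily close to those of a group of Heisenberg type.
\item[$(iii)$] There is a family of groups $G_\gamma$, $\gamma>0$, such that \eqref{R} holds on $G_\gamma$ for some $p>1$ if and only if $\gamma$ is irrational and is not a Liouville number.
\end{enumerate}
\end{prop}

In particular, the statement in \cite{CC} is false in general. We do not decide whether \eqref{R} holds in the whole range \eqref{ST} on convex groups which are not regular; this case can arise only for $d_2\ge3$.

Our starting point is the method of Jeong, Lee and Ryu \cite{JLR} for the twisted Laplacian. They write the spectral projection as an integral of the Schr\"odinger propagator, split this integral dyadically in time, and reach the endpoint by a $TT^*$ argument with off-diagonal estimates (compare Bak and Seeger \cite{BS}). Their propagator is periodic, so the difficult times are the short ones. On $G$ there is no period, and the difficulty is at long times. We show that the pieces decay precisely when the eigenvalues $\lambda_k$ stay polynomially far from linear functions. The relevance of the radical and of the Hessians of $\lambda_k$ was first observed in \cite{BFG}. Our lower bounds use Knapp's example, as in \cite{IL}.

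Section 2 contains the representation formula and the $TT^*$ argument. The positive results are proved in Section 3 and the negative ones in Section 4. The examples are constructed in Section 5. Throughout, $K=1+|k|$, $S$ is the unit sphere of $\R^{d_2}$, and constants may depend on $G$.

\section{Preliminaries}

\subsection{Representation formula for $\cP_\lambda$}
With $L_m$ the Laguerre polynomial of degree $m$ and type $0$, let
\[
\Phi_k(z)=\prod_{j=1}^nL_{k_j}(\tfrac12|z_j|^2)e^{-|z_j|^2/4},\qquad z\in\C^n\cong\R^{2n}.
\]
Up to a constant, this is a diagonal special Hermite function. We have $|\Phi_k|\le\Phi_k(0)=1$ and $\|\Phi_k\|_2^2=(2\pi)^n$. The special Hermite functions are uniformly bounded. Multiplication by a coordinate, or differentiation, takes each of them to a combination of its neighbors, with coefficients bounded by a constant times the square root of the indices \cite[Chapter 1]{Th}. Hence
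\begin{equation}\label{phi}
|z^\alpha\partial^\beta\Phi_k(z)|\lesssim_{\alpha,\beta}K^{(|\alpha|+|\beta|)/2}.
\end{equation}

A \emph{frame} at $\mu$ is an orthonormal system $v_1,\dots,v_n\in\C^{d_1}$ of eigenvectors of $iJ_\mu$ with positive eigenvalues. When a frame is given, we label the $b_j$ accordingly, in whatever order, and we extend the frame to be constant along rays. Put
\[
A_\mu x=\big(\sqrt{2b_j(\mu)}\,\langle x,v_j\rangle\big)_{j=1}^n\in\C^n .
\]
The operator $L^\mu$ is the sum of $n$ planar twisted Laplacians with field strengths $b_j$ and the Euclidean Laplacian of $\ker J_\mu$. It follows (see \cite{MM,Ni}) that, for bounded compactly supported $F$, the convolution kernel of $F(L)$ is
\[
c_G\int_\Omega\sum_k\int_{\ker J_\mu}F(\lambda_k(\mu)+|\tau|^2)\,e^{i(\mu\cdot u+\tau\cdot x)}\,\Phi_k(A_\mu x)\,b_1\cdots b_n\,d\tau\,d\mu .
\]
The sum over $k$ does not depend on the frame. For $\omega\in S\cap\Omega$ set
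\begin{align*}
w_k(\omega)&=c_G\,b_1(\omega)\cdots b_n(\omega)\,\lambda_k(\omega)^{-n-d_2},\\
E_{k,\omega}(\lambda)&=\lambda_+^{n+d_2-1}\,e^{i\lambda\,\omega\cdot u/\lambda_k(\omega)}\,\Phi_k\big(\sqrt{\lambda/\lambda_k(\omega)}\,A_\omega x\big).
\end{align*}
In polar coordinates the kernel of $F(L)$ becomes $\int F(\lambda)\cK(\lambda,\cdot)\,d\lambda$, where
\begin{equation}\label{rep}
\cK(\lambda,x,u)=\int_S\sum_k\Big(\int_{\ker J_\omega}E_{k,\omega}(\lambda-|\tau|^2)e^{i\tau\cdot x}d\tau\Big)w_k(\omega)\,d\omega .
\end{equation}
If $r=0$, the inner integral means $E_{k,\omega}(\lambda)$.

At most $R^n/(b_1\cdots b_n)$ indices $k$ satisfy $\lambda_k(\omega)\le R$. Also $\lambda_k(\omega)\ge\|J_\omega\|\gtrsim1$. Summing dyadically gives
\begin{equation}\label{tail}
\sum_kw_k(\omega)\lesssim1,\qquad \sum_{k:\,\lambda_k(\omega)\ge R}w_k(\omega)\lesssim R^{-d_2}.
\end{equation}
So $\cK$ is continuous, and bounded for bounded $\lambda$. We define $\cP_\lambda f=f*\cK(\lambda,\cdot)$. For $f\in L^1\cap L^2$,
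\begin{equation}\label{planch}
\|F(L)f\|_2^2=\int|F(\lambda)|^2\langle\cP_\lambda f,f\rangle\,d\lambda .
\end{equation}

\subsection{Decomposition in time}
Let $1=\sum_{j\ge0}\psi_j(t)$ be a smooth, even, dyadic partition of unity, with $\psi_j$ supported in $|t|\sim2^j$ for $j\ge1$. Take a real $\chi\in C_c^\infty(0,\infty)$ with $\chi(1)=1$, and set
\[
\cP[\psi_j]=\frac1{2\pi}\int\psi_j(t)e^{it(1-L)}\chi(L)\,dt=m_j(L),\qquad m_j(\lambda)=\frac{\widehat\psi_j(\lambda-1)\chi(\lambda)}{2\pi}.
\]
The kernel of $\cP[\psi_j]$ at $g$ is the $j$th Littlewood--Paley piece of $\chi\cK(\cdot,g)$, evaluated at $\lambda=1$. Thus $\cP_1=\sum_j\cP[\psi_j]$, with bounded pointwise convergence of the kernels. This leads to the following condition, in which $\mathcal C^\sigma$ is the H\"older--Zygmund space, normed by $\sup_j2^{j\sigma}\|\check\psi_j*h\|_\infty$:
\begin{equation}\label{H}
\sup_{g\in G}\|\chi\,\cK(\cdot,g)\|_{\mathcal C^\sigma(\R)}<\infty\qquad\text{for all }\chi\in C_c^\infty(0,\infty).
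\end{equation}

\begin{lemma}\label{TT}
If \eqref{H} holds for some $\sigma>0$, then \eqref{D} holds with the same $\sigma$, and \eqref{R} holds for $1\le p\le p_\circ:=2(\sigma+1)/(\sigma+2)$.
\end{lemma}

\begin{proof}
The kernel of $e^{-itL}\chi(L)$ at $g$ is the Fourier transform of the compactly supported function $\chi\cK(\cdot,g)$. This gives \eqref{D}.

For \eqref{R} we follow \cite{BS,JLR}, with Bourgain's summation argument \cite{Bo}. We have $\|\cP[\psi_j]\|_{1\to\infty}\lesssim2^{-j\sigma}$ and $\|\cP[\psi_j]\|_{2\to2}\lesssim2^j$. So, for a set $E$ of finite measure,
\[
\langle\cP_11_E,1_E\rangle\lesssim\sum_j\min\big(2^j|E|,\,2^{-j\sigma}|E|^2\big)\lesssim|E|^{2/p_\circ}.
\]
By dilation the same bound holds for $\cP_\lambda$ on the support of $\chi$. Then \eqref{planch} gives $\|\cP[\psi_j]1_E\|_2\lesssim2^{j/2}|E|^{1/p_\circ}$. Hence
\[
|\langle\cP_11_E,1_F\rangle|\lesssim\sum_j\min\big(2^{j/2}|E|^{1/p_\circ}|F|^{1/2},\,2^{-j\sigma}|E||F|\big)\lesssim|E|^{1/p}|F|^{1/q'},
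\]
where $\frac1q=\frac{\sigma}{2\sigma+1}$ and $\frac1p-\frac1q=\frac1{\sigma+1}$. Thus $\cP_1$ is of restricted weak type $(p,q)$, and by symmetry of restricted weak type $(q',p')$. The points $(\frac1p,\frac1q)$ and $(\frac1{q'},\frac1{p'})$ differ in both coordinates, and their midpoint is $(\frac1{p_\circ},\frac1{p_\circ'})$. The Marcinkiewicz theorem yields \eqref{R} for $p=p_\circ$. Interpolation with $p=1$ finishes the proof.
\end{proof}

\subsection{The eigenvalues of $J_\mu$}

\begin{lemma}\label{gap}
There is a nonzero homogeneous polynomial $\Delta$ with $\Omega=\{\Delta\ne0\}$ which has the following property. Let $N\ge1$, $\omega_0\in S$ and $|\Delta(\omega_0)|\ge1/N$. Then on a ball of radius $\sim N^{-1/2}$ about $\omega_0$ we have $b_j\gtrsim N^{-1/2}$, and there is an analytic frame for which the derivatives of order $l$ of $b_j$ and $v_j$ are $O(N^{l/2})$.
\end{lemma}

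\begin{proof}
Let $s$ be the maximal number of distinct eigenvalues of $iJ_\mu$, and let $\Delta(\mu)=\det\big(\tr(iJ_\mu)^{a+b}\big)_{0\le a,b<s}$. This vanishes if there are fewer than $s$ eigenvalues. Otherwise it equals $\prod_am_a\prod_{a<b}(\nu_a-\nu_b)^2$, where the $\nu_a$ are the eigenvalues and the $m_a$ their multiplicities. Hence the distinct eigenvalues at $\omega_0$, among which are $\pm b_j$, are separated by $\gtrsim N^{-1/2}$. They stay so on a ball of radius $\sim N^{-1/2}$, and they cannot split there because $s$ is maximal. Writing the spectral projections as contour integrals of the resolvent, we see that they are analytic, with derivatives $O(N^{l/2})$. We obtain the frame by projecting a frame at $\omega_0$ and orthonormalizing.
\end{proof}

We use Rellich's theorem in this form \cite[Chapter II, \S6]{Ka}: a Hermitian matrix which depends analytically on a real parameter has eigenvalues and an orthonormal eigenbasis which are analytic on the whole parameter interval.

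\begin{lemma}\label{line}
Let $G$ be a M\'etivier group and $c\in[0,\infty)^n\setminus\{0\}$. Then $\Lambda_c$ is not affine on any segment in $\Omega$ whose line misses the origin.
\end{lemma}

\begin{proof}
Along the line $\mu_0+s\nu$ the eigenvalues of $iJ_\mu$ are analytic in $s\in\R$ and never vanish. So $n$ of them are positive for all $s$. On the segment these are the $b_j$, in some order. Hence $\Lambda_c$ continues analytically from the segment to a function on $\R$ which is $\gtrsim|c||\mu_0+s\nu|$. Such a function is not affine.
\end{proof}

If $d_2\ge2$, the lemma shows that $V_D\cap[0,\infty)^n=\{0\}$. By compactness, $\dist(2k+\one,V_D)\gtrsim K$. So M\'etivier groups with $d_2\ge2$ are nonresonant, and the last assertion of Theorem \ref{main} follows from the rest.

\section{Proofs of the theorems: Sufficiency part}

In this section $\lambda$ lies in a fixed compact interval of $(0,\infty)$. All bounds are uniform in $(x,u)$. By Lemma \ref{TT} it is enough to verify \eqref{H}.

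\subsection*{General two-step groups}

\begin{prop}\label{holder}
Condition $(c)$ of Theorem \ref{main} implies \eqref{H} for some $\sigma>0$.
\end{prop}

\begin{proof}
We find $\varepsilon,C>0$ such that, for every large $N$,
\begin{equation}\label{split}
\cK=\cK^N+O(N^{-\varepsilon}),\qquad|\cK^N(\lambda,g)-\cK^N(\lambda',g)|\lesssim N^C|\lambda-\lambda'|^\varepsilon .
\end{equation}
Taking $N$ to be a small negative power of $|\lambda-\lambda'|$ then shows that $\cK$ is uniformly H\"older continuous in $\lambda$. Below, $C$ and $\varepsilon$ may change from line to line.

By \eqref{tail}, two kinds of terms in \eqref{rep} can be put in the error. The first are those with $\omega$ in a set of measure $O(N^{-\varepsilon})$. The set $\{|\Delta|<1/N\}$ is of this kind, by the sublevel set estimate for a nonzero polynomial. The second are those with $K>N$ and $\min_jb_j(\omega)\gtrsim N^{-1/2}$, since then $\lambda_k(\omega)\gtrsim N^{1/2}$.

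\smallskip
\emph{The case $r\ge1$.} Fix $\omega$ and $k$ with $K\le N$, and put $v=\omega\cdot u/\lambda_k(\omega)$. Then $E_{k,\omega}(s)=e^{isv}a(s)$, where $a$ vanishes for $s\le0$. Since $n+d_2-1\ge1$, \eqref{phi} shows that $a$ has Lipschitz constant $O(N)$ for bounded $s$. The inner integral in \eqref{rep} is
\[
\int_{\ker J_\omega}e^{i((\lambda-|\tau|^2)v+\tau\cdot x)}a(\lambda-|\tau|^2)\,d\tau .
\]
It is $O(N(1+|v|)^{-1/2})$, by van der Corput's lemma \cite[Chapter VIII]{St} in one of the variables $\tau$. Its Lipschitz constant in $\lambda$ is $O(N(1+|v|))$. So it is H\"older continuous of order $1/3$ with constant $O(N)$. Summing with \eqref{tail} gives \eqref{split}.

\smallskip
\emph{The case $r=0$.} We may work in one chamber $D$. Let $\mathcal F$ be the space of functions on $D$ spanned by $b_1,\dots,b_n$ and the linear functions. Fix a norm on $\mathcal F$ and a basis $(f_j)$. The functions in $\mathcal F$ are analytic and $D$ is connected, so the functionals $f\mapsto\partial^\alpha f(\mu_0)$ span $\mathcal F^*$ for any $\mu_0\in D$. Hence there are multi-indices $\alpha_i$ for which
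\[
W=\det\big(\partial^{\alpha_i}f_j\big)_{i,j}\not\equiv0 .
\]
Choose $m\ge1$ with $m\ge|\alpha_i|$ for all $i$.

The function $W$ is homogeneous and algebraic. It therefore satisfies an equation $P_0+P_1W+\dots+P_lW^l=0$ with polynomial coefficients and $P_0\not\equiv0$. If $\omega\in S\cap D$ and $|W(\omega)|<1/N$, then $|P_0(s\omega)|\lesssim1/N$ for $1\le s\le2$. Consequently
\[
\Sigma_N=\{\omega\in S\cap D:\ |\Delta(\omega)|\ge1/N,\ |W(\omega)|\ge1/N\}
\]
contains all of $S\cap D$ but a set of measure $O(N^{-\varepsilon})$.

Let $K\le N$ and $\omega_0\in\Sigma_N$. Write $u=|u|\theta$ with $\theta\in S$, and put
\[
\phi(\mu)=\frac{\mu\cdot\theta}{\lambda_k(\mu)},\qquad\gamma=\phi(\omega_0),\qquad f=\mu\cdot\theta-\gamma\lambda_k=(\phi-\gamma)\lambda_k\in\mathcal F .
\]
If $|\gamma|K$ is small, then $\|f\|\gtrsim1$. Otherwise we consider $f$ modulo linear functions, and nonresonance gives
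\[
\|f\|\gtrsim|\gamma|\dist(2k+\one,V_D)\gtrsim K^{-\kappa-1}.
\]
By Cramer's rule and Lemma \ref{gap}, $|\partial^{\alpha_i}f(\omega_0)|\gtrsim N^{-C}$ for some $i$. Since $\phi(\omega_0)=\gamma$, Leibniz's rule shows that some derivative of $\phi$ of order between $1$ and $m$ has size $\gtrsim N^{-C}$ at $\omega_0$. As $\phi$ is homogeneous of degree zero, this is also true of a directional derivative in local coordinates on $S$. The derivatives of order at most $m+1$ are $O(N^C)$ near $\omega_0$. So the lower bound persists on the cap of radius $N^{-C_1}$ about $\omega_0$, for a large constant $C_1$.

Cover $\Sigma_N$ by $O(N^C)$ such caps $B$. Take smooth functions $\chi_B\ge0$ supported in them, with first derivatives $O(N^C)$, whose sum is at most $1$ and equals $1$ on $\Sigma_N$. On each cap use the frame of Lemma \ref{gap}. The contribution of $D$ to $\cK^N$ is defined as the sum, over $B$ and $K\le N$, of
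\[
I(\lambda)=\int E_{k,\omega}(\lambda)w_k(\omega)\chi_B(\omega)\,d\omega .
\]
The phase of this integral is $\lambda|u|\phi$. The amplitude contains the factor $\Phi_k(Mx)$, where $M=\sqrt{\lambda/\lambda_k}\,A_\omega$ is invertible because $r=0$. For a derivative $\partial$ in $\lambda$ or $\omega$,
\begin{equation}\label{chain}
\partial\big[\Phi_k(Mx)\big]=\big\langle(\partial M)M^{-1}z,\nabla\Phi_k(z)\big\rangle\big|_{z=Mx}.
\end{equation}
By \eqref{phi} this is $O(N^C)$, uniformly in $x$. We apply van der Corput's lemma in the direction found above, or integrate by parts if the derivative has order one. We obtain
\[
|I(\lambda)|\lesssim N^C(1+|u|)^{-1/m},\qquad|I'(\lambda)|\lesssim N^C(1+|u|).
\]
Thus $I$ is H\"older continuous of order $1/(m+1)$ with constant $O(N^C)$. There are $O(N^C)$ terms, so \eqref{split} follows.
\end{proof}

This proves that $(c)$ implies $(a)$ and $(b)$ in Theorem \ref{main}.

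\subsection*{Regular M\'etivier groups}
Cover $S$ by finitely many small caps which carry smooth frames, and take a subordinate partition of unity. For one cap and one $k$, put
\[
h=\lambda_k/K,\qquad v=u/K=|v|\theta,\qquad\phi(\omega)=\omega\cdot\theta/h(\omega).
\]
Then $h\sim1$, and $h$ and $\phi$ have bounded derivatives, uniformly in $k$ and $\theta$. The corresponding term of \eqref{rep} is
\[
\cK_k(\lambda)=K^{-n-d_2}\int e^{i\lambda|v|\phi(\omega)}a(\lambda,\omega)\,d\omega .
\]
Now $(\partial^\alpha M)M^{-1}=O(1)$ for every $\alpha$. Iterating \eqref{chain} and using \eqref{phi}, we get $|\partial_{\lambda,\omega}^\alpha a|\lesssim K^{|\alpha|}$.

Let $0<\sigma\le(d_2-1)/2$. Suppose that
\begin{equation}\label{osc}
\Big|\int e^{it\phi(\omega)}a(\omega)\,d\omega\Big|\lesssim K^{d_2-1}t^{-\sigma},\qquad t>0,
\end{equation}
for all amplitudes $a$ supported in the cap with $|\partial^\alpha a|\lesssim K^{|\alpha|}$. Set $R=K+|v|$. Each $\lambda$-derivative of $\cK_k$ produces a factor $R$ and an amplitude of the same type. We use \eqref{osc} if $|v|\ge K$, and the trivial bound otherwise. This gives
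\[
|\partial_\lambda^l\cK_k|\lesssim K^{-n-1}R^{l-\sigma},\qquad l\ge0 .
\]
So the $j$th Littlewood--Paley piece of $\chi\cK_k$ is $O\big(K^{-n-1}R^{-\sigma}\min(1,2^{-j}R)^l\big)$. With $l\ge\sigma$ we get $\|\chi\cK_k\|_{\mathcal C^\sigma}\lesssim K^{-n-1}$, which is summable over $k\in\N_0^n$. Therefore \eqref{osc} implies \eqref{H}.

\begin{proof}[Proof of Theorem \ref{convex} $(ii)$: Sufficiency]
We prove \eqref{osc} with $\sigma=(d_2-1)/2$. It is trivial for $t\le K^2$. For $t\ge K^2$ the amplitude is smooth at the scale $t^{-1/2}$. We split the integral into caps of that radius, linearize $\phi$ on each, and integrate by parts. The integral is then bounded by a constant times $\int(1+t^{1/2}|\nabla\phi|)^{-d_2}d\omega$. So it suffices to prove that, in our cap,
\begin{equation}\label{sub}
|\{\omega:|\nabla\phi(\omega)|\le\varepsilon\}|\lesssim(K\varepsilon)^{d_2-1},\qquad\varepsilon>0 .
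\end{equation}

Near a point of $\Omega$, the eigenvalues attached to the smooth frame are a permutation of the ordered ones. By continuity their Hessians are positive semidefinite everywhere. Hence $\nabla^2h\ge K^{-1}\nabla^2\lambda_0$. The kernel of $\nabla^2\lambda_0$ is the radial direction, and chords of a small cap are uniformly transversal to it. Taylor's formula and Euler's identity give
\[
h(\omega')-\nabla h(\omega)\cdot\omega'\gtrsim K^{-1}|\omega-\omega'|^2 .
\]
Put $y=\omega/h(\omega)$, $y'=\omega'/h(\omega')$ and $\nu=\nabla h/|\nabla h|$. Since $\nabla h(\omega)\cdot y=1$, the last inequality says that $\nu(\omega)\cdot(y-y')\gtrsim K^{-1}|\omega-\omega'|^2$. Adding the symmetric inequality, we find
\[
|\nu(\omega)-\nu(\omega')|\gtrsim K^{-1}|\omega-\omega'| .
\]
Finally, $\nabla\phi=(\theta-\phi\nabla h)/h$. So $|\nabla\phi|\le\varepsilon$ forces $\nu$ to lie within $O(\varepsilon)$ of $\theta$ or $-\theta$. This proves \eqref{sub}.
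\end{proof}

\begin{proof}[Proof of Theorem \ref{two}: Sufficiency]
Let $h_c=\sum c_jh_j$ with $c\in[0,\infty)^n\setminus\{0\}$. Since $h_c>0$ on $\R$, the function $h_c+h_c''$ is not identically zero. The order of its zeros is upper semicontinuous in $(c,\vartheta)$, and translation by $2\pi$ permutes the $h_j$. By compactness, $m^*<\infty$.

Let $\omega=(\cos\vartheta,\sin\vartheta)$ and $\phi=\omega\cdot\theta/h_c$. Suppose that the first $m^*$ derivatives of $\phi$ vanish at $\vartheta_0$, and put $\gamma=\phi(\vartheta_0)$. Then $f=\omega\cdot\theta-\gamma h_c$ vanishes there to order at least $m^*+1$. As $\omega\cdot\theta$ has only simple zeros, $\gamma\ne0$. But then $f+f''=-\gamma(h_c+h_c'')$ has a zero of order at least $m^*-1$, which is impossible.

By compactness, $\sum_{l=1}^{m^*}|\phi^{(l)}|\gtrsim1$ uniformly in $\vartheta$, $\theta$ and $|c|\sim1$. We apply this with $c=(2k+\one)/K$. Since $\|a\|_\infty+\|a'\|_1\lesssim K$, van der Corput's lemma on finitely many short intervals gives \eqref{osc} with $\sigma=1/m^*$. Lemma \ref{TT} now yields the stated range.
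\end{proof}

\section{Proofs of the theorems: Necessity part}

Throughout this section $r=0$. Let $U$ be a closed ball near which $J_\mu$ is invertible and a smooth frame is given. For $\eta\in C_c^\infty(U)$ define
\begin{equation}\label{test}
f(x,u)=\int e^{i\mu\cdot u}\eta(\mu)\Phi_k(A_\mu x)\,d\mu .
\end{equation}
The function $\Phi_k(A_\mu\,\cdot)$ is an eigenfunction of $L^\mu$ with eigenvalue $\lambda_k(\mu)$. So $F(L)f$ is obtained by replacing $\eta$ with $F(\lambda_k)\eta$. Note that $\lambda_k\sim K$ on $U$.

If $G$ is a M\'etivier group and $k=0$, no frame is needed. Indeed, $\Phi_0(A_\mu x)=\exp(-\frac14\langle(-J_\mu^2)^{1/2}x,x\rangle)$ is smooth for all $\mu\neq0$.

\begin{lemma}\label{knapp}
Suppose that \eqref{R} holds. If $\Theta\subset U$ is a rectangular box on which $\lambda_k$ varies by $O(\varepsilon)$, then
\[
|\Theta|^{\frac2p-1}\lesssim K^C\varepsilon,
\]
with constants independent of $k$, $\Theta$ and $\varepsilon$.
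\end{lemma}

\begin{proof}
Let $\eta$ be a bump function adapted to $\Theta$. By Plancherel's theorem, $\|f\|_2^2\sim|\Theta|$. Integrating by parts in \eqref{test} and using \eqref{phi}, we see that $|f|$ is at most $O(K^C|\Theta|)$ times a bump which decays to high order away from $|x|\le1$ and from the box dual to $\Theta$ in $u$. Hence $\|f\|_p\lesssim K^C|\Theta|^{1-1/p}$. The spectrum of $f$ lies in an interval of length $O(\varepsilon)$ on which $\lambda\sim K$. So \eqref{planch} and \eqref{R} give $\|f\|_2^2\lesssim K^C\varepsilon\|f\|_p^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: Necessity]
Fix a chamber $D$ and a ball $U\subset D$ as above. Let $\delta=\dist(2k+\one,V_D)$; we may assume $\delta<1$. Then $\lambda_k=\ell+O(\delta)$ on $U$, where $\ell$ is linear and $|\nabla\ell|\lesssim K$.

Assume $(a)$, and let $\delta<\varepsilon\le1$. Take $\Theta$ with a side of length $\sim\varepsilon/K$ in the direction of $\nabla\ell$ and all other sides of length $\sim1$. Lemma \ref{knapp} gives $\varepsilon^{2-2/p}\gtrsim K^{-C}$. Letting $\varepsilon$ decrease to $\delta$, we obtain nonresonance because $p>1$.

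Assume $(b)$. Fix a nonzero $\eta\ge0$, and fix $\chi$ with $\chi(\lambda_k/K)=1$ on $U$ for all $k$. By \eqref{D} and dilation,
\[
\|e^{-itL}f\|_\infty\lesssim K^{Q/2}(Kt)^{-\sigma}\|f\|_1\lesssim K^Ct^{-\sigma},\qquad t>0 .
\]
On the other hand, $e^{-itL}f(0,t\nabla\ell)=\int e^{it(\ell-\lambda_k)}\eta\,d\mu$ has modulus $\gtrsim1$ as long as $t\delta$ is below a small constant. Hence $\delta\gtrsim K^{-C/\sigma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}: Necessity]
Take $k=0$ and a box with a side $\varepsilon$ normal to a level set of $\lambda_0$ and $d_2-1$ tangential sides $\varepsilon^{1/2}$. As $\varepsilon\to0$, Lemma \ref{knapp} shows that \eqref{ST} is necessary. This completes the proof of $(ii)$.

For $(i)$, suppose that \eqref{R} holds for some $p>2(3d_2+2)/(3d_2+8)$. We show that $G$ is convex.

First, $\nabla^2\lambda_k(\mu_0)$ has rank $d_2-1$ whenever $\mu_0\in\Omega$, and for $k=0$ whenever $\mu_0\ne0$. If not, its kernel has dimension at least two and contains a direction tangent to the level set. In that direction we may lengthen the side of the box from $\varepsilon^{1/2}$ to $\varepsilon^{1/3}$, and $\lambda_k$ still varies by $O(\varepsilon)$. Lemma \ref{knapp} then gives $(\frac2p-1)(\frac{d_2+1}2-\frac16)\ge1$, contrary to the choice of $p$.

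It remains to show that $\nabla^2b_j(\mu_0)\ge0$ for $\mu_0\in\Omega$. Let $B\subset\Omega$ be a small ball about $\mu_0$ in the affine hyperplane $\mu_0+\mu_0^\perp$. Let $\rho(c,\mu)$ be the least eigenvalue of the Hessian of $\Lambda_c|_B$. Since the radial direction is in the kernel of the full Hessian, the first step shows that
\begin{equation}\label{nonzero}
\rho(2k+\one,\mu)\ne0\qquad\text{for all }k\text{ and all }\mu\in B .
\end{equation}
The function $\Lambda_\one=\lambda_0$ is half the trace norm of $J_\mu$, hence convex. So $\rho(\one,\mu)>0$, and $\rho(c+s\one,\mu)$ is strictly increasing in $s$.

Suppose that $\rho(e_j,\mu_0)<0$. Then $\rho(c^*,\mu_0)=0$ for some $c^*=e_j+s\one$ with $s>0$. We claim that $\rho(c^*,\cdot)$ vanishes on all of $B$. Otherwise $\rho(c^*,\mu_1)\ne0$ for some $\mu_1\in B$. Adding a small multiple of $\one$ of suitable sign to $c^*$, we find $c\in(0,\infty)^n$ such that $\rho(c,\mu_0)$ and $\rho(c,\mu_1)$ have opposite signs. This is an open condition on $c$, and the rays through the points $2k+\one$ are dense in $(0,\infty)^n$. The intermediate value theorem now contradicts \eqref{nonzero}.

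Thus $\Lambda_{c^*}|_B$ is convex and its Hessian is singular everywhere. The constant rank theorem, applied where the rank is maximal, gives two points of $B$ at which the gradient of $\Lambda_{c^*}|_B$ is the same. By convexity, $\Lambda_{c^*}$ is affine on the segment joining them. This contradicts Lemma \ref{line}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}: Necessity]
Choose $k$ and $\vartheta_0$ such that $h=\sum(2k_j+1)h_j$ has the property that $h+h''$ vanishes to order $m_*-2$ at $\vartheta_0$. Let $\ell$ be the linear function on $\R^2$ whose restriction to the circle agrees with $h$ to first order at $\vartheta_0$. On the circle $\ell+\ell''=0$, so $h-\ell$ vanishes to order $m_*$. Use the analytic frame near $\vartheta_0$, and a box with sides $\varepsilon$ along $\nabla\ell$ and $\varepsilon^{1/m_*}$ across. Lemma \ref{knapp} gives $(\frac2p-1)(1+\frac1{m_*})\ge1$, that is, $p\le\frac{2m_*+2}{2m_*+1}$.
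\end{proof}

\section{Examples}

We now prove Proposition \ref{ex}. Identify $\R^4$ with the quaternions, with imaginary units $\mathsf e_1,\mathsf e_2,\mathsf e_3$. For imaginary $a$ and $b$, the map $x\mapsto ax+xb$ is skew-symmetric and has the eigenvalues $i(\pm|a|\pm|b|)$.

\subsection*{Proof of $(i)$}
For $0<\beta\le\alpha<1$ let
\[
J_\mu x=(\mu_1\mathsf e_1+\mu_2\mathsf e_2)x+x(\alpha\mu_1\mathsf e_1+\beta\mu_2\mathsf e_2).
\]
Then $h_1=1+q$ and $h_2=1-q$, where $q=(\alpha^2\cos^2\vartheta+\beta^2\sin^2\vartheta)^{1/2}$. So the group is a M\'etivier group and is not of Heisenberg type. Since $q+q''=\alpha^2\beta^2q^{-3}$,
\[
\sum_jc_j(h_j+h_j'')=c_1+c_2+(c_1-c_2)\alpha^2\beta^2q^{-3}.
\]
The maximum of $\alpha^2\beta^2q^{-3}$ is $\alpha^2/\beta$, attained at $\vartheta=\pi/2$. Also $\lambda_0=2|\mu|$. Thus the group is convex if and only if $\alpha^2\le\beta$. By Theorem \ref{convex}, this is exactly when \eqref{R} holds up to $p=6/5$.

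Now let $\beta=\alpha^2/2$. The critical points of $q^{-3}$ are nondegenerate, so $m^*\le4$. For $c=(1,3)$ there is a double zero at $\pi/2$. Hence $m_*=m^*=4$, and by Theorem \ref{two} the estimate \eqref{R} holds if and only if $p\le10/9$.

\subsection*{Proof of $(ii)$}
A Clifford module provides skew-symmetric matrices $\Gamma(\mu)$, linear in $\mu\in\R^{d_2}$, with $\Gamma(\mu)^2=-|\mu|^2I$. Fix an integer $s\ge1$ and a small $\delta>0$. Write $\mu=(\mu',\mu_{d_2})$ and $B_j\mu=(\mu',j\delta\mu_{d_2})$ for $1\le j\le s$. Define $a_1,\dots,a_s$ by
\begin{equation}\label{vand}
1+\sum_{j=1}^sa_j(j\delta)^{1-2l}=0,\qquad l=1,\dots,s .
\end{equation}
Equivalently, $\sum_j\frac{a_j}{j\delta}(j^{-2})^{l-1}=-\delta^{2l-2}$. This is a Vandermonde system whose matrix does not depend on $\delta$, so $a_j=O(\delta)$.

On the tensor product of $s+1$ copies of the module, let $J_\mu$ be the sum of $\Gamma(\mu)$ acting on the first factor and of $2a_j\Gamma(B_j\mu)$ acting on the $(j+1)$st factor, $1\le j\le s$. The summands commute, and their joint eigenspaces are smooth in $\mu\ne0$. For small $\delta$ the positive eigenvalues of $iJ_\mu$ are $|\mu|+\sum_j\pm2a_j|B_j\mu|$, and all choices of signs occur equally often. So the group is a regular M\'etivier group, $n$ is even, and $\lambda_0=n|\mu|$. As $\delta\to0$, the matrices $J_\mu$ converge to those of a group of Heisenberg type.

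Let $k$ have the entry $n/2$ at one eigenvalue with all signs positive, and zero entries elsewhere. Then
\[
\lambda_k(\mu)=2n\Big(|\mu|+\sum_ja_j|B_j\mu|\Big).
\]
Expand $\lambda_k(\mu',1)$ in powers of $|\mu'|^2$. By \eqref{vand}, the coefficients of $|\mu'|^2,\dots,|\mu'|^{2s}$ vanish. Hence, near $(0,1)$,
\[
\lambda_k(\mu)=\lambda_k(0,1)\mu_{d_2}+O(|\mu'|^{2s+2}).
\]
Apply Lemma \ref{knapp} to a box with one side $\varepsilon$ and $d_2-1$ sides $\varepsilon^{1/(2s+2)}$. It shows that \eqref{R} requires
\[
\Big(\frac2p-1\Big)\Big(1+\frac{d_2-1}{2s+2}\Big)\ge1 .
\]
For a given $p>1$ this fails when $s$ is large.

\subsection*{Proof of $(iii)$}
Let $d_1=8$, $d_2=3$, and $\nu=\mu_2\mathsf e_2+\mu_3\mathsf e_3$. Define $G_\gamma$ by
\[
J_\mu(x,y)=(\mu_1\mathsf e_1x+x\nu,\ \gamma\nu y).
\]
Here $r=0$. Up to order, the $b_j$ are
\[
|\mu_1|+|\nu|,\qquad\big||\mu_1|-|\nu|\big|,\qquad\gamma|\nu|,\qquad\gamma|\nu| .
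\]
On each chamber $|\mu_1|$ is linear and $|\nu|$ is not. So $\dist(2k+\one,V_D)$ is comparable to the absolute value of the coefficient of $|\nu|$ in $\lambda_k$. Where $|\mu_1|<|\nu|$, this coefficient is comparable to $K$. Where $|\mu_1|>|\nu|$, it equals $2(k_1-k_2)+2\gamma(k_3+k_4+1)$.

Thus $G_\gamma$ is nonresonant if and only if there is $\kappa$ such that $|a-\gamma b|\gtrsim(|a|+b)^{-\kappa}$ for all integers $a$ and $b\ge1$. This says that $\gamma$ is irrational and is not a Liouville number. Theorem \ref{main} completes the proof.

\end{document}
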